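\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\numberwithin{equation}{section}
\newcommand{\e}{\varepsilon}
\newcommand{\HH}{\mathcal H}
\newcommand{\D}{\mathcal D}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\rk}{\operatorname{rk}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\newtheorem{thm}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{claim}[equation]{Claim}
\theoremstyle{remark}
\newtheorem{rem}[equation]{Remark}

\title[Large nodal domains]{On the number of large nodal domains\\
of random spherical harmonics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $N(f,A)$ be the number of nodal domains of area at least $A/n^2$
of a Gaussian spherical harmonic $f$ of degree $n$. We prove that
$N(f,A)/n^2$ is bounded from below by a fixed negative power of $A$,
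outside an event whose probability is exponentially small in $n$.
A lower bound with the same power holds for the mean density of large
nodal domains of every smooth isotropic Gaussian field on the plane
whose correlations tend to zero.

Thus the areas of nodal domains have a power-law tail, as the critical
percolation model of Bogomolny and Schmit predicts. No positivity of
correlations is used.
\end{abstract}

\maketitle

\section{Introduction}

Let $f$ be the Gaussian spherical harmonic of degree $n$ on the unit
sphere, that is, the centered Gaussian function with the covariance
$P_n(\cos d(x,y))$, where $P_n$ is the Legendre polynomial. Nazarov
and Sodin \cite{NS1} proved that, with overwhelming probability, $f$
has $(a+o(1))n^2$ nodal domains, where $a>0$. Most of these domains
have area of order $n^{-2}$. To count the larger ones, put
\[
N(f,A)=\#\{\text{nodal domains of $f$ of area at least } A/n^2\}.
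\]
Trivially, $N(f,A)\le 4\pi n^2/A$. This paper is about the opposite
inequality: \emph{is $N(f,A)/n^2$ also bounded from below by a power
of $A$}?

The question is a test of the conjecture of Bogomolny and Schmit
\cite{BS} that nodal domains behave like the clusters of
\emph{critical} planar percolation. Their model predicts that
$N(f,A)$ is of order $A^{-96/91}n^2$. A positive density of clusters
is present at every value of the percolation parameter, so the
theorem of \cite{NS1} does not detect criticality. A power-law tail
for the sizes of finite clusters occurs only at the critical value.

Two lines of earlier work bear on this question. The first develops
the barrier method of \cite{NS1,NS2}. Following Sarnak and Wigman
\cite{SW}, Beliaev and Wigman \cite{BW} showed that the areas of nodal
domains have a limiting distribution with unbounded support. But a
barrier prescribes the function along the whole boundary of a domain,
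and the resulting lower bounds are exponentially small in a power
of~$A$.

The second line uses percolation theory. Beffara and Gayet \cite{BG}
proved Russo--Seymour--Welsh estimates for Gaussian fields with
positive and sufficiently fast decaying correlations; see
\cite{MV,KT} for later developments. These estimates yield many large
nodal domains. They rest on the FKG inequality, which fails for
spherical harmonics and for their scaling limit, the random plane
wave. Without that inequality, Muirhead, Rivera and Vanneuville
\cite{MRV} proved, for a class of planar fields $F$ that includes the
random plane wave, that $\{F>\ell\}$ has an unbounded component for
$\ell<0$ and has none for $\ell>0$. At the level $\ell=0$, this still
allows a picture made of two huge intertwined nodal domains and of
bounded domains whose sizes have a rapidly decaying tail. We show that
such a picture does not occur.

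\begin{thm}\label{thm.sphere}
There is a numerical constant $\beta$ such that, for all $A\ge2$ and
$n\ge1$,
\[
\PP\bigl\{N(f,A)<A^{-\beta}n^2\bigr\}\le 3\exp\bigl(-A^{-\beta}n\bigr).
\]
\end{thm}

Here $A$ may grow as a small power of $n$. The proof makes little use
of the eigenfunction equation, and it applies to isotropic fields in
general.

\begin{thm}\label{thm.plane}
Let $\rho$ be a probability measure on $(0,\infty)$ with
$\int\lambda^8\,d\rho(\lambda)<\infty$, and let $F$ be the centered
Gaussian field on $\R^2$ with the covariance $K(|x-y|)$, where
\[
K(t)=\int J_0(\lambda t)\,d\rho(\lambda).
\]
Let $N_R(F,A)$ be the number of nodal domains of $F$ of area at least
$A$ that are contained in the disk $\{|x|<R\}$. Then, for
$A\ge A_0(\rho)$,
\[
\liminf_{R\to\infty}\frac{\E N_R(F,A)}{\pi R^2}\ge A^{-\beta},
\]
where $\beta$ is a numerical constant that does not depend on $\rho$.
\end{thm}

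\begin{rem}
Up to normalization, Theorem~\ref{thm.plane} covers every sufficiently
smooth centered Gaussian field that is invariant under the isometries
of the plane and whose correlations tend to zero. Nothing is assumed
about their sign or their rate of decay. The random plane wave
corresponds to $\rho=\delta_1$.
\end{rem}

\begin{rem}[What is not proved]
Our value of $\beta$ is enormous, and we do not come near the predicted
exponent $96/91$. We have no control over the shape of the domains we
find. In particular, we do not obtain Russo--Seymour--Welsh estimates,
and we do not exclude that the random plane wave also has an unbounded
nodal domain.
\end{rem}

The proof has three steps. Fix a large scale $L$, and let $\e$ be a
negative power of $L$. The components of $\{f>\e\}$ and $\{f<-\e\}$
that are at least $L$ wavelengths across will be called
\emph{continents}.

\smallskip\par\noindent{\bf I}. The density of continents is at least
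$L^{-C}$. We bound their number from below by the number of places
where a path in $\{f\ge-\e\}$ crosses a path in $\{f\le\e\}$. On an
auxiliary projective plane, whose size is a power of $L$, topology
forces such a crossing with probability $\gtrsim\e$. A crossing is
local and survives small perturbations, so it can be transferred to
the given field.

\smallskip\par\noindent{\bf II}. The same counting inequality, read in
the other direction, shows that a continent is typically linked to
other continents within $\{f\ge-\e\}$ at only boundedly many places.

\smallskip\par\noindent{\bf III}. A single Cameron--Martin shift, taken
from a family of polynomial size, destroys all these links and leaves
a large isolated nodal domain.

\smallskip
Viewing small critical values as switches goes back to \cite{BS}.
Nazarov and Sodin \cite{NS3} used such switches, together with
planarity, to bound the variance of the number of nodal domains from
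below. Steps II and III owe much to their argument. The count in
Step~I is in the spirit of Burton and Keane \cite{BK}. An auxiliary
closed surface (a torus) also plays an important role in \cite{MRV}.

\subsection*{Notation}
The letters $c$ and $C$ denote positive constants that may depend on
$\rho$, as may the constants implicit in $\lesssim$, $\gtrsim$ and
$\simeq$. Constants called \emph{numerical} do not depend on $\rho$.
We write $\D(x,R)$ for the open geodesic disk of radius $R$ centered
at $x$. A set is $r$-\emph{separated} if the distances between its
points are at least $r$.

\section{Main tools}\label{sec.tools}

\subsection{Gaussian ensembles on large spheres}
Fix $\rho$ as in Theorem~\ref{thm.plane}. Let $S_n$ be the sphere of
radius $n$. A \emph{$\rho$-ensemble on $S_n$} is a centered Gaussian
function $f$ with the covariance
\[
K_n(x,y)=\int P_{j(\lambda)}\Bigl(\cos\frac{d(x,y)}n\Bigr)\,d\rho(\lambda),
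\]
where $j$ is a measurable function with values in $\{0,1,2,\dots\}$
and $|j(\lambda)-n\lambda|\le2$. It has unit variance, and its law is
invariant under rotations and under $f\mapsto-f$. For $\rho=\delta_1$
and $j=n$ we get the rescaled spherical harmonic of degree $n$. For
any $\rho$ we may take all $j(\lambda)$ even, and then $f(-x)=f(x)$.
By the $\rho$-ensemble on $S_\infty=\R^2$ we mean the field $F$.

Let $\HH$ be the Cameron--Martin space of $f$, with the norm
$\|\cdot\|$. For $h\in\HH$, we have $|h|\le\|h\|$ and
$|\nabla h|\lesssim\|h\|$ everywhere.

\begin{claim}\label{cl.smooth}
For all $x$ and $T\ge1$, we have
$\PP\{\|f\|_{C^2(\D(x,3))}>T\}\lesssim e^{-cT^2}$.
\end{claim}

Indeed, the moment condition gives
$\E|\Delta f(x)|^2+\E|\Delta^2f(x)|^2\lesssim1$. By elliptic
regularity and the Sobolev embedding, the $C^2$-norm in question has
bounded mean, and Gaussian concentration gives the claim.

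\begin{claim}\label{cl.cov}
Let $1\le R\le\sqrt n$. In normal coordinates,
\[
\bigl|K_n(y,y')-K(|y-y'|)\bigr|\lesssim R/n,\qquad |y|,|y'|\le R.
\]
\end{claim}

\begin{proof}
Hilb's asymptotics \cite[Theorem~8.21.6]{Sz} gives
$P_j(\cos\theta)=J_0((j+\frac12)\theta)+O(\theta^2)$, uniformly in
$j\ge0$ and $0\le\theta\le\pi/2$. It remains to note that
$d(y,y')=|y-y'|+O(R^3/n^2)$ and that $J_0$ and $K$ are Lipschitz.
\end{proof}

\begin{claim}[Coupling]\label{cl.couple}
Let $R,T\ge1$, $0<\delta<1$, and $R^3\delta^{-4}\le n,n'\le\infty$.
Any two $\rho$-ensembles $f$ on $S_n$ and $f'$ on $S_{n'}$ can be
realized on one probability space so that, in normal coordinates,
\[
\max_{|y|\le R}|f(y)-f'(y)|\lesssim T\delta
\]
outside an event of probability $\lesssim R^2\delta^{-2}e^{-cT^2}$.
\end{claim}

\begin{proof}
Take a $\delta$-net of the disk with $\lesssim R^2\delta^{-2}$ points.
Let $\Sigma$ and $\Sigma'$ be the covariance matrices of $f$ and $f'$
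on this net. By Claim~\ref{cl.cov}, the operator norm of
$\Sigma-\Sigma'$ is $\lesssim\delta^2$. Hence that of
$\Sigma^{1/2}-\Sigma'^{1/2}$ is $\lesssim\delta$. Realize the values on
the net as $\Sigma^{1/2}\xi$ and $\Sigma'^{1/2}\xi$ with the same
standard Gaussian vector $\xi$. Each difference then has variance
$\lesssim\delta^2$. Between the points of the net, use
Claim~\ref{cl.smooth}.
\end{proof}

\begin{claim}[Non-degeneracy]\label{cl.nondeg}
Let $k\ge1$, $r>0$, and $n\ge n_0(k,r)$. If $x_1,\dots,x_k$ are
$r$-separated points in a disk of radius $n^{1/3}$, then the covariance
matrix of $(f(x_i),\nabla f(x_i))_{i\le k}$ is bounded from below by
$c(k,r)>0$.
\end{claim}

\begin{proof}
The difference estimated in Claim~\ref{cl.cov} has bounded derivatives
up to the third order. By interpolation, its $C^2$-norm on
$\{|y|,|y'|\le n^{1/3}\}$ tends to zero. So it suffices to treat the
field $F$.

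Suppose the claim fails along a sequence of configurations. Passing to
a subsequence, split the points into groups of bounded diameter that
move away from each other. Since $K$, $K'$ and $K''$ tend to zero at
infinity, the groups become independent. In the limit, one of them
gives a relation
\[
\sum_s\bigl(a_sF(x_s)+b_s\cdot\nabla F(x_s)\bigr)=0\quad\text{a.s.},
\]
with distinct $x_s$ and with all $(a_s,b_s)\ne0$. Then, for some
$\lambda>0$,
\[
\sum_s(a_s+i\,b_s\cdot\xi)\,e^{ix_s\cdot\xi}=0,\qquad
\xi=\lambda(\cos z,\sin z),
\]
for all real $z$, and hence for all complex $z$. Put $z=\theta+it$ with
a generic $\theta$, and let $t\to+\infty$. One of the exponentials
exceeds all the others by a factor $\exp(ce^t)$, while its coefficient
is a non-zero Laurent polynomial in $e^t$. This is a contradiction.
\end{proof}

In particular, by Bulinskaya's lemma, for large $n$ any given number is
almost surely a regular value of $f$. We use this without further
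mention.

Call a point $x$ \emph{$\tau$-singular} if $|f(x)|\le\tau^2$ and
$|\nabla f(x)|\le\tau$.

\begin{claim}[Singular points do not cluster]\label{cl.sing}
Let $n\ge n_0(k,r)$, $1\le R\le n^{1/3}-1$, $T\ge1$, and
$\tau\le\min(1,r/4)$. The probability that
$\|f\|_{C^2(\D(x,R+1))}\le T$ and that $\D(x,R)$ contains $k$
$r$-separated $\tau$-singular points is at most
$C(k,r)(R^2T^3\tau^2)^k$.
\end{claim}

\begin{proof}
Within distance $\tau$ of a $\tau$-singular point, we have
$|f|\lesssim T\tau^2$ and $|\nabla f|\lesssim T\tau$. Consider the set
of $r/2$-separated $k$-tuples in $\D(x,R+1)$ at which these two
inequalities hold. On our event, its volume is at least
$c(k)\tau^{2k}$. By Claim~\ref{cl.nondeg}, its mean volume is at most
$C(k,r)(R^2T^3\tau^4)^k$. Apply Chebyshev's inequality.
\end{proof}

\begin{claim}[Existence of the shift]\label{cl.shift}
For every $q\ge1$, there are $r\in(0,\frac1{100}]$ and $B\ge1$ with the
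following property. Let $n$ be large, and let $Q$ be a set of at most
$q$ points in a disk of radius $n^{1/3}$. Then there is $h_Q\in\HH$
such that

\par\noindent{\rm (i)} $\|h_Q\|\le B$;

\par\noindent{\rm (ii)} $h_Q\ge1$ at all points within distance $3r$
of $Q$;

\par\noindent{\rm (iii)} $|h_Q|\le\frac1{10}$ at all points of the disk
at distance at least $B$ from $Q$.
\end{claim}

\begin{proof}
If $Q$ is empty, take $h_Q=0$. Otherwise put $r_0=\frac1{100}$ and
define $r_j$ inductively. By Claim~\ref{cl.nondeg}, for every
$r_j$-separated set $Q'$ of at most $q$ points of the disk, there is a
function $\sum_{x\in Q'}a_xK_n(\cdot,x)$ equal to $2$ on $Q'$ whose
coefficients and gradient are bounded by a constant $C_j$. Put
$r_{j+1}=\min\bigl(r_j/2,\,1/(4C_j)\bigr)$ and $r=r_q$.

Choose maximal $r_j$-separated subsets $Q_j$ of $Q$ so that
$Q_0\subset Q_1\subset\dots$. For some $j<q$ we have $Q_{j+1}=Q_j$, and
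then every point of $Q$ is within $r_{j+1}$ of $Q_j$. Let $h_Q$ be the
function corresponding to $Q'=Q_j$. It is at least $1$ within distance
$4r_{j+1}$ of $Q_j$, which gives (ii). The coefficients are bounded,
which gives (i). Property (iii) follows from Claim~\ref{cl.cov}, since
$K$ tends to zero at infinity.
\end{proof}

\subsection{Probabilistic claims}
We need two classical facts about Gaussian measures; see \cite{Bog}.
For a measurable set $\mathcal A$ of functions, let $\mathcal A_{+t}$
consist of all $g+h$ with $g\in\mathcal A$ and $\|h\|\le t$. Let $\Phi$
be the standard normal distribution function.

\begin{claim}[Isoperimetry of Sudakov--Tsirelson and Borell]\label{cl.iso}
If $\PP\{f\in\mathcal A\}\ge\Phi(s)$, then
$\PP\{f\in\mathcal A_{+t}\}\ge\Phi(s+t)$.
\end{claim}

The second fact is the Cameron--Martin formula combined with the
Cauchy--Schwarz inequality.

\begin{claim}\label{cl.CM}
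For $h\in\HH$, we have
$\PP\{f\in\mathcal A\}\ge e^{-\|h\|^2}\,\PP\{f+h\in\mathcal A\}^2$.
\end{claim}

\section{Islands}\label{sec.islands}

\subsection{Main lemma}
From now on, $L$ is sufficiently large in terms of $\rho$, and
\[
\e=L^{-7},\qquad M=L^{100}.
\]
An \emph{island} of a function $g$ is a component of $\{g>-\e/2\}$ that
contains a connected subset of $\{g>\e/2\}$ of area at least $\sqrt L$.
If $|u|<\e/2$ on the closure of an island, then $g+u$ is negative on
its boundary and positive on that subset. So the island contains a
nodal domain of $g+u$ of area at least $\sqrt L$.

\begin{lemma}\label{lemma}
There is a numerical constant $b$ with the following property. If
$L\ge L_0(\rho)$, $L^{400}\le n<\infty$, and $f$ is a $\rho$-ensemble
on $S_n$, then for every $x\in S_n$,
\[
\PP\bigl\{\D(x,2M)\text{ contains an island of }f\bigr\}\ge L^{-b}.
\]
\end{lemma}

We first deduce the two theorems from the lemma.

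\subsection{Proof of Theorem~\ref{thm.plane}}
Put $L=A^2$. Apply Claim~\ref{cl.couple} with $R=2M$,
$T=\delta^{-1/2}$, and a small $\delta$. For a sufficiently large $n$,
it couples $F$ with a $\rho$-ensemble $f$ on $S_n$ so that
$|F-f|<\e/2$ on $\{|y|\le2M\}$ with probability at least
$1-\frac12L^{-b}$. Passing to normal coordinates does not decrease
areas. Hence, with probability at least $\frac12L^{-b}$, a given disk
of radius $2M$ contains a nodal domain of $F$ of area at least $A$.
Packing the plane with such disks, we see that the lower limit in the
theorem is $\gtrsim L^{-b-200}$. \hfill$\Box$

\subsection{Proof of Theorem~\ref{thm.sphere}}
This step follows the concentration argument of \cite{NS1}. The bound
is trivial if $n\le A^\beta$, so let $n>A^\beta$. Put
$L=\max(A^2,L_0)$ and $p=L^{-b}$. Since $A\ge2$, the number $L$ is at
most a fixed power of $A$. In particular, $n\ge L^{400}$ if $\beta$ is
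large. View $f$ as a function on $S_n$.

Choose $J\simeq n^2M^{-2}$ disjoint disks $\D(x_i,2M+1)$. Let
$\mathcal A$ be the set of spherical harmonics that have an island in
at least $pJ/2$ of the disks $\D(x_i,2M)$. By Lemma~\ref{lemma},
$\PP(\mathcal A)\ge p/2$.

For a spherical harmonic $u$ of degree $n$, we have
\[
\int_{S_n}u^2=\frac{4\pi n^2}{2n+1}\,\|u\|^2
\qquad\text{and}\qquad
u(x)^2\lesssim\int_{\D(x,1)}u^2,
\]
the latter being the usual mean-value inequality. So the number of
closed disks $\overline{\D}(x_i,2M)$ on which $\max|u|\ge\e/2$ is
$\lesssim n\|u\|^2\e^{-2}$. This is at most $pJ/4$ if $\|u\|\le t$,
where $t^2=c\,p\,\e^2M^{-2}n$. Therefore, every function in
$\mathcal A_{+t}$ has at least $pJ/4$ nodal domains of area at least
$A$ on $S_n$.

If $\beta$ is large, then $t\ge2\sqrt{2\log(2/p)}$, and
Claim~\ref{cl.iso} gives
$\PP\{f\notin\mathcal A_{+t}\}\le e^{-t^2/8}$. Finally, for large
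$\beta$ we have $pJ/4\ge A^{-\beta}n^2$ and $t^2/8\ge A^{-\beta}n$.
\hfill$\Box$

\section{Continents}\label{sec.continents}

The rest of the paper is the proof of Lemma~\ref{lemma}. In this
section, $f$ is a $\rho$-ensemble on $S_n$ with $L^{38}\le n<\infty$.
We fix
\[
k=400,\qquad q=10^4k,\qquad \Lambda=100kL,
\]
and take $r$ and $B$ from Claim~\ref{cl.shift} for this $q$. They do
not depend on $L$. The word \emph{singular}, without a parameter, will
mean $L^{-3}$-singular.

\subsection{Good points}
We call a point $x$ \emph{good} if the following three conditions hold
in the disk $\D(x,L^2)$:

\smallskip\par\noindent{\bf (a)} $\|f\|_{C^2}\le\log L$;

\par\noindent{\bf (b)} there are no $k$ $r$-separated singular points;

\par\noindent{\bf (c)} every path of diameter at least $1$ contains a
point that is not $L^{-1/20}$-singular.

\smallskip\noindent
Otherwise $x$ is \emph{bad}. By (b), if $x$ is good, then the singular
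points in $\D(x,L^2)$ are covered by $k$ disks of radius $r$.

\begin{claim}\label{cl.good}
A given unit disk contains a bad point with probability
$\lesssim L^{-400}$.
\end{claim}

\begin{proof}
By Claim~\ref{cl.smooth}, we may assume that $\|f\|_{C^2}\le\log L$ on
the concentric disk of radius $2L^2$. By Claim~\ref{cl.sing},
condition (b) then fails with probability
$\lesssim(L^{-2}\log^3L)^{400}$. If (c) fails, then one of
$\lesssim L^4$ fixed disks of radius $2$ contains $10^4$ points that
are $10^{-5}$-separated and $L^{-1/20}$-singular. This has probability
$\lesssim L^4(L^{-1/10}\log^3L)^{10^4}$.
\end{proof}

\subsection{Lifting paths by the gradient flow}
Let $x$ be at distance at least $r$ from the singular set, let
$f(x)\ge-L^{-6}$, and let $|t|\le2\e$. If $f(x)\ge t$, put $U(x,t)=x$.
Otherwise follow the gradient line from $x$ upwards until $f$ reaches
the value $t$, and let $U(x,t)$ be the point reached. Along the way
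$|f|\le L^{-6}$. Hence $|\nabla f|>L^{-3}$ as long as we are at
distance less than $r$ from $x$. So we reach the level $t$ after
travelling at most $2L^{-3}<r$. The map $U$ is therefore well defined
and continuous. We call it the \emph{lift}.

A \emph{positive terminal} is a point that lies on a path in
$\{f\ge2\e\}$ of diameter between $2L$ and $4L$. A \emph{positive
anchor} is a point joined to a positive terminal by a path of length at
most $1$ along which $f$ does not decrease. Negative terminals and
anchors are the positive ones for $-f$.

\begin{claim}\label{cl.anchor}
Let $x$ be good, and let $\gamma$ be a path in $\D(x,L^2/2)$ of
diameter at least $\Lambda/2$. Then $\gamma$ has a subpath of diameter
$3L$ at distance at least $3$ from the singular set. If $f\ge-\e$ on
$\gamma$, then $\gamma$ contains a positive anchor. If $f\le\e$ on
$\gamma$, then it contains a negative anchor.
\end{claim}

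\begin{proof}
The distance from a suitable point of $\gamma$ takes on $\gamma$ all
values in $[0,50kL]$. Its values at the points of $\gamma$ that are
within $3$ of the singular set are covered by $k$ intervals of length
$7$. So some interval of length $3L$ is free of such values, and this
gives the subpath. If $f\ge-\e$ on it, then its lift to the level
$2\e$ has diameter between $2L$ and $4L$. Hence all its points are
positive anchors. The last statement follows by replacing $f$ with
$-f$.
\end{proof}

\subsection{The counting inequality}
A \emph{positive continent} is a component of $\{f>\e\}$ of diameter at
least $L$. A \emph{negative continent} is such a component of
$\{f<-\e\}$. Let $V_+$ and $V_-$ be their numbers, and put
$V=V_++V_-$. Since $\pm\e$ are regular values, $V$ is finite, and each
continent is bounded by finitely many smooth loops. Every terminal lies
in a continent of the same sign.

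Given a disk $\D$, let $X_+(\D)$ be the space of formal sums, with
coefficients in $\mathbb Z/2$, of paths in $\D\cap\{f\ge-\e\}$ that
either are closed or have both ends in positive continents. Define
$X_-(\D)$ in the same way, using $\{f\le\e\}$ and negative continents.
The ends of a non-closed path of one kind never lie on a path of the
other kind. So the intersection number modulo $2$ is a well-defined
bilinear form $\alpha\cdot\gamma$ on $X_+(\D)\times X_-(\D)$. We denote
its rank by $\rk\D$.

\begin{claim}\label{cl.rank}
If the disks $\D_i$ are pairwise disjoint, then $\sum_i\rk\D_i\le V$.
\end{claim}

\begin{proof}
Put $X_\pm=\bigoplus_iX_\pm(\D_i)$. The intersection form on
$X_+\times X_-$ has rank $\sum_i\rk\D_i$. Let $X_\pm^0\subset X_\pm$
consist of the sums that have an even number of ends in each
continent. This subspace has codimension at most $V_\pm$.

Take $\alpha\in X_+^0$ and $\gamma\in X_-^0$. Joining the ends in pairs
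inside the continents, we get cycles $\alpha+\alpha'$ and
$\gamma+\gamma'$ with $\alpha'\subset\{f>\e\}$ and
$\gamma'\subset\{f<-\e\}$. The chain $\alpha'$ does not meet
$\gamma+\gamma'$, and $\gamma'$ does not meet $\alpha$. Two cycles on
the sphere have zero intersection number, so $\alpha\cdot\gamma=0$.
Thus the form vanishes on $X_+^0\times X_-^0$, and its rank is at most
$V_++V_-$.
\end{proof}

\section{Lower bound for the number of continents}\label{sec.many}

A \emph{cross} consists of a path $\alpha$ in $\{f\ge-\e/2\}$ whose
ends are positive terminals and a path $\gamma$ in $\{f\le\e/2\}$ whose
ends are negative terminals, such that $\alpha\cdot\gamma=1$. We say
that a disk contains the cross if it contains $\alpha$, $\gamma$, and
the four paths that witness that the ends are terminals.

\begin{claim}\label{cl.cross}
Let $m=\lceil L^{38}\rceil$, and let $f$ be an even $\rho$-ensemble on
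$S_m$. Then a given disk of radius $4\Lambda$ contains a cross with
probability $\gtrsim L^{-83}$.
\end{claim}

\begin{proof}
View $f$ as a function on the projective plane $S_m/\{\pm1\}$. Every
nodal loop is two-sided, so it bounds a disk. The complement of the
union of these closed disks is connected and non-orientable. Hence it
contains a non-contractible loop, and $f$ has constant sign on this
loop.

Let $\mathcal A^\pm$ be the event that $\{\pm f>0\}$ contains a
non-contractible loop. By the symmetry $f\mapsto-f$, each of these two
events has probability at least $\frac12$. By Claim~\ref{cl.iso}, the
function $f$ belongs to both $(\mathcal A^+)_{+\e/2}$ and
$(\mathcal A^-)_{+\e/2}$ with probability at least
$2\Phi(\e/2)-1\ge\e/4$. By Claim~\ref{cl.good}, a bad point exists with
probability $\lesssim m^2L^{-400}$. So, with probability at least
$\e/5$, all points are good and there are non-contractible loops
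\[
\Gamma_+\subset\{f\ge-\e/2\},\qquad \Gamma_-\subset\{f\le\e/2\}.
\]
Two non-contractible loops in the projective plane have intersection
number $1$.

Divide $\Gamma_+$ into consecutive arcs of diameters between
$\Lambda/2$ and $\Lambda$. By Claim~\ref{cl.anchor}, we can choose a
positive anchor on each arc. At every chosen anchor, insert a trip to
its terminal and back. This does not change the homology class, and it
presents $\Gamma_+$ as a sum of paths $\alpha_i\subset\{f\ge-\e/2\}$ of
diameter at most $2\Lambda+2$ whose ends are positive terminals.
Present $\Gamma_-$ as a sum of paths $\gamma_j$ in the same way.

Since $\sum_{i,j}\alpha_i\cdot\gamma_j=1$, some pair
$(\alpha_i,\gamma_j)$ is a cross. It lies in a disk of radius
$3\Lambda$, and it lifts to the sphere. Therefore, with probability at
least $\e/5$, one of $\lesssim m^2$ fixed disks of radius $4\Lambda$
contains a cross. The claim follows by rotation invariance, since
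$\e m^{-2}\simeq L^{-83}$.
\end{proof}

From now on, $f$ and $n$ are as in Lemma~\ref{lemma}.

\begin{claim}\label{cl.many}
$\E V\gtrsim n^2L^{-85}$.
\end{claim}

\begin{proof}
Couple $f$ with an even $\rho$-ensemble on $S_m$, using
Claim~\ref{cl.couple} with $R=L^2$, $\delta=L^{-8}$, and $T=\log L$.
Outside an event of probability at most $L^{-100}$, the two functions
differ by at most $\e/2$ on $\{|y|\le L^2\}$.

Suppose that this holds and that the even ensemble has a cross in
$\{|y|<4\Lambda\}$. Carry the cross to the disk
$\D=\D(x,4\Lambda)\subset S_n$ by means of normal coordinates. This
changes distances by a factor $1+o(1)$. We get $f\ge-\e$ on $\alpha$
and $f\le\e$ on $\gamma$. On the four witnessing paths, $f$ has the
proper sign and $|f|\ge3\e/2$. Hence $\alpha\in X_+(\D)$ and
$\gamma\in X_-(\D)$, so $\rk\D\ge1$.

Thus $\E\rk\D\gtrsim L^{-83}$. It remains to apply Claim~\ref{cl.rank}
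to $\simeq n^2L^{-2}$ disjoint disks of radius $4\Lambda$.
\end{proof}

\section{Many continents have few gates}\label{sec.gates}

\subsection{Discarding exceptional continents}
Fix a covering of $S_n$ by $\lesssim n^2$ unit disks. For a unit disk
$\D$, let $V(\D)$ be the number of continents that meet it.

\begin{claim}\label{cl.moment}
$\E\,V(\D)^{3/2}\lesssim1$.
\end{claim}

\begin{proof}
Every continent that meets $\D$ also meets the concentric circle of
radius $2$. So $V(\D)$ exceeds the number of solutions of $f=\pm\e$ on
this circle by at most one.

Suppose that $f=\e$ has at least $j\ge2$ solutions on the circle, and
that the $C^2$-norm of $f$ near the circle is at most $T$. Two of the
solutions lie on an arc of length $\simeq1/j$. By Rolle's theorem, on
this arc we have $|f'|\lesssim T/j$ and $|f-\e|\lesssim T/j^2$, where
$f'$ is the tangential derivative. By Claim~\ref{cl.nondeg}, the part
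of the circle where these two inequalities hold has mean length
$\lesssim T^2j^{-3}$.

Take $T=C\log j$ and use Claim~\ref{cl.smooth}. We see that there are
at least $j$ solutions with probability $\lesssim j^{-2}\log^2j$. The
same is true for the level $-\e$.
\end{proof}

Call a continent \emph{tame} if all its points are good and its
diameter is at most $M$. By H\"older's inequality and
Claims~\ref{cl.good} and~\ref{cl.moment}, the mean number of continents
that contain a bad point is $\lesssim n^2L^{-400/3}$. A continent of
diameter greater than $M$ meets $\gtrsim M$ disks of the covering, so
the mean number of such continents is $\lesssim n^2/M$. Hence
\begin{equation}\label{eq.tame}
\E\,\#\{\text{continents that are not tame}\}\lesssim n^2L^{-100}.
\end{equation}

\subsection{Bridges and gates}
Fix a maximal $\Lambda$-separated set $Z\subset S_n$. The disks
$\D(z,\Lambda)$, $z\in Z$, cover the sphere. Let $\Omega$ be a tame
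positive continent. A \emph{bridge} from $\Omega$ is a path in
$\{f\ge-\e\}$ of diameter at most $\Lambda$ that starts in $\Omega$ and
ends in another positive continent. A point $z\in Z$ is a \emph{gate}
of $\Omega$ if some bridge from $\Omega$ starts in $\D(z,\Lambda)$. For
negative continents, replace $f$ with $-f$.

\begin{claim}\label{cl.gate}
A point $z\in Z$ is a gate of at most $2\rk\D(z,6\Lambda)$ tame
continents of each sign.
\end{claim}

\begin{proof}
Let $z$ be a gate of $d\ge1$ tame positive continents. Choose a
corresponding bridge for each of them. These bridges
$\alpha_1,\dots,\alpha_d$ lie in $\D(z,2\Lambda)$. Since
$\D(z,\Lambda)$ contains a good point, Claim~\ref{cl.anchor} applies to
all paths in $\D(z,6\Lambda)$.

Let $\Omega'$ be any positive continent. Its boundary lies in
$\{f=\e\}$, and $\alpha_s\cdot\partial\Omega'$ is the number of ends of
$\alpha_s$ in $\Omega'$, modulo $2$. We replace $\partial\Omega'$ by an
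element $\gamma_{\Omega'}$ of $X_-(\D(z,6\Lambda))$ without changing it
inside $\D(z,2\Lambda)$.

To do this, take the components of
$\partial\Omega'\cap\D(z,5\Lambda)$ that meet $\D(z,2\Lambda)$. There
are finitely many of them. Those that are loops are kept as they are.
Each of the others begins and ends with an arc that crosses the annulus
$4\Lambda\le d(\cdot,z)\le5\Lambda$. By Claim~\ref{cl.anchor}, both of
these arcs contain negative anchors. Cut the component at two such
anchors, and continue it to their terminals. Let $\gamma_{\Omega'}$ be
the sum of the resulting paths.

The matrix $(\alpha_s\cdot\gamma_{\Omega'})$ is the incidence matrix of
the graph whose vertices are the positive continents and whose edges
are the bridges $\alpha_s$. This graph has no loops, and at least $d$
of its vertices are not isolated. A connected component with $v\ge2$
vertices contributes $v-1\ge v/2$ to the rank. Hence
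$\rk\D(z,6\Lambda)\ge d/2$. Negative continents are treated in the same
way.
\end{proof}

Call a continent \emph{simple} if it is tame and has at most $10^4$
gates.

\begin{claim}\label{cl.simple}
There is a point $x_0\in S_n$ such that $\D(x_0,1)$ meets a simple
positive continent with probability $\gtrsim L^{-255}$.
\end{claim}

\begin{proof}
Comparing areas, we see that each point of $Z$ has fewer than $1000$
other points of $Z$ within distance $12\Lambda$. So the disks
$\D(z,6\Lambda)$ can be split into $1000$ families of pairwise disjoint
disks. By Claims~\ref{cl.rank} and~\ref{cl.gate}, the sum of the
numbers of gates of all tame continents is at most $4000V$. Hence at
most $V/2$ tame continents fail to be simple.

By Claim~\ref{cl.many} and \eqref{eq.tame}, the mean number of simple
continents is $\gtrsim n^2L^{-85}$. By symmetry, the same is true for
the positive ones. So some disk $\D$ of our covering meets, on average,
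$\gtrsim L^{-85}$ simple positive continents. Let $p$ be the
probability that it meets at least one. By H\"older's inequality and
Claim~\ref{cl.moment}, this average is $\lesssim p^{1/3}$.
\end{proof}

\section{Turning a continent into an island}\label{sec.surgery}

Take $x_0$ from Claim~\ref{cl.simple}, and put
$\mathfrak D=\D(x_0,2M)$. Note that $2M\le n^{1/3}$. Fix an $r$-net of
$\mathfrak D$ with $\lesssim M^2$ points. For each subset $Q$ of this
net with at most $q$ points, fix a function $h_Q$ as in
Claim~\ref{cl.shift}. These functions are not random, and there are at
most $L^{201q}$ of them.

\begin{claim}\label{cl.surgery}
If a simple positive continent $\Omega$ meets $\D(x_0,1)$, then, for
some $Q$, the function $g=f-4\e h_Q$ has an island in $\mathfrak D$.
\end{claim}

\begin{proof}
Since $\Omega$ is tame, its $10\Lambda$-neighbourhood lies in
$\mathfrak D$.

\smallskip\par\noindent{\em Choice of $Q$.}
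Let $z$ be a gate of $\Omega$. By condition (b), there is
$R_z\in[3\Lambda,4\Lambda]$ such that the annulus
$R_z\le d(\cdot,z)\le R_z+L$ contains no singular points. Call a
singular point \emph{controlled} if it lies in $\D(z,R_z)$ for some
gate $z$, and \emph{free} otherwise. A free point is at distance at
least $L$ from every controlled point, and at distance at least
$3\Lambda+L$ from every gate.

In each disk $\D(z,R_z)$, choose a maximal $r$-separated set of
singular points. Altogether we choose at most $10^4k=q$ points.
Replace each of them by a nearest point of the net, and let $Q$ be the
resulting set. Put $h=h_Q$. Then $h\ge1$ within distance $r$ of the
controlled points. Also, $|h|\le\frac1{10}$ at the points of
$\mathfrak D$ within distance $1$ of the free points.

\smallskip\par\noindent{\em A large part of $\Omega$ survives.}
The continent $\Omega$ contains a path of diameter at least $L/2$. As
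in the proof of Claim~\ref{cl.anchor}, this path has a subpath of
diameter $L/(4q)$ at distance at least $B+1$ from $Q$. By condition
(c), the subpath contains $\gtrsim L$ points that are $2$-separated and
not $L^{-1/20}$-singular.

At each such point $x$, we have $f(x)>\e$, and either $f(x)>L^{-1/10}$
or $|\nabla f(x)|>L^{-1/20}$. In both cases, condition (a) shows that
$f>\e$ on a sector with vertex $x$, angle $2\pi/3$, and radius
$cL^{-1/10}/\log L$. (In the second case, the sector is directed along
the gradient.)

Let $W$ be the union of the subpath and these sectors. It is a
connected subset of $\Omega$. Its area is $\gtrsim L^{4/5}/\log^2L$,
which exceeds $\sqrt L$. On $W$, we have $g>\e-\frac4{10}\e>\e/2$.
Hence the component $I$ of $\{g>-\e/2\}$ that contains $W$ is an
island of $g$.

\smallskip\par\noindent{\em The island stays near $\Omega$.}
It remains to show that $I$ lies in the $\Lambda$-neighbourhood of
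$\Omega$. Suppose that it does not. Take a path $\gamma$ in $I$ that
starts in $W$, and stop it when its distance from $\Omega$ first
reaches $\Lambda$. On $\gamma$, we have $f>4\e h-\e/2$. Therefore, on
$\gamma$,
\begin{align*}
f&>-(4B+1)\e>-L^{-6} &&\text{everywhere},\\
f&>3\e &&\text{within distance $r$ of the controlled points},\\
f&>-\e &&\text{within distance $1$ of the free points}.
\end{align*}

Choose a continuous function $t$ with values in $[-\e,2\e]$ that equals
$-\e$ within distance $1$ of the free points and equals $2\e$ at
distance at least $2$ from all of them. At the points of $\gamma$
within distance $r$ of the singular set, we already have $f>t$. Leave
these points in place, and replace every other point $x$ of $\gamma$
by its lift $U(x,t(x))$.

We obtain a continuous path $\gamma'$ in $\{f\ge-\e\}$. It starts in
$\Omega$ and ends at distance at least $\Lambda-1$ from $\Omega$.
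Moreover,
\begin{equation}\label{eq.high}
f\ge2\e\ \text{ on $\gamma'$, except at distance less than $3$ from a
free point.}
\end{equation}

Let $y$ be the last point of $\gamma'$ in $\overline\Omega$. Then
$f(y)=\e$. By \eqref{eq.high}, the point $y$ is within distance $3$ of
a free point. Hence it is at distance at least $3\Lambda$ from every
gate of $\Omega$.

On the other hand, follow $\gamma'$ from $y$ until the diameter of the
traversed piece reaches $\Lambda/2$. By Claim~\ref{cl.anchor}, this
piece has a subpath of diameter $3L$ at distance at least $3$ from the
singular set. By \eqref{eq.high}, the subpath lies in a positive
continent. By the choice of $y$, this continent is not $\Omega$.
Adding a short path from $\Omega$ to $y$, we get a bridge from $\Omega$
that starts within distance $1$ of $y$. So $\Omega$ has a gate within
distance $\Lambda+1$ of $y$, which is a contradiction.
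\end{proof}

\begin{proof}[Proof of Lemma~\ref{lemma}]
By Claims~\ref{cl.simple} and~\ref{cl.surgery}, there is a non-random
set $Q$ such that
\[
\PP\bigl\{f-4\e h_Q\text{ has an island in }\mathfrak D\bigr\}
\gtrsim L^{-255-201q}.
\]
Since $\|4\e h_Q\|\le4\e B\le1$, Claim~\ref{cl.CM} shows that $f$
itself has an island in $\mathfrak D$ with probability
$\gtrsim L^{-510-402q}$. By rotation invariance, the same holds for
every disk of radius $2M$. This proves the lemma with $b=403q$, and
with it both theorems.
\end{proof}

\end{document}
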